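# A better-than-2 approximation for minimum-cost 2-edge-connected spanning subgraphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a deterministic polynomial-time $(2-10^{-13})$-approximation for the minimum-cost 2-edge-connected spanning subgraph problem with arbitrary nonnegative costs. The best previous ratio was 2, due to Khuller and Vishkin (1994). The main ingredient is a decomposition theorem that lets a relative greedy algorithm for tree augmentation discard edges of the tree itself.

## 1. Introduction

In the *2-edge-connected spanning subgraph problem* (2-ECSS), we are given a 2-edge-connected multigraph $G=(V,E)$ with costs $c:E\to\mathbb Q_{\ge0}$. We seek a cheapest $H\subseteq E$ such that $(V,H)$ is 2-edge-connected. Each edge may be used at most once.

**Previous results.** Frederickson and JáJá [FJ] gave a 3-approximation, and Khuller and Vishkin [KV] gave a 2-approximation. Jain [J] extended the factor 2 to survivable network design. Beating 2 for 2-ECSS has remained a central open problem; see [CDKS, HK]. Smaller ratios were known in special cases:

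- For unit costs, the ratio is slightly below $5/4$ [B+, HLL].
- For costs in $\{0,1\}$, a ratio below 2 is due to Grandoni, Jabal Ameli and Traub [GJT].
- If a spanning tree has cost zero (weighted tree augmentation), Traub and Zenklusen [TZ] obtained $1.5+\varepsilon$. Cohen-Addad, Drygala, Klein and Svensson [CDKS] improved this to $1.49$. Ravi, Zhang and Zlatin [RZZ] extended the ratio $1.5+\varepsilon$ to Steiner tree augmentation.
- For strictly positive costs of aspect ratio $M$, Hommelsheim and Kollenberg [HK] obtained $2-1/(5M+3)$.

We resolve the general case.

**Theorem 1.** *2-ECSS with arbitrary nonnegative costs has a deterministic polynomial-time $(2-10^{-13})$-approximation algorithm.*

We have not optimized the constant or the very large exponent of the running time. The guarantee is relative to the integral optimum.

**Approach.** The Khuller–Vishkin solution splits into a tree $T$ and a set $U$ of links covering it. As in [GJT], one can improve $U$ by the relative greedy method [Z, CN, TZ]. This only breaks even when $c(T)=c(U)=\mathrm{OPT}$.

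We therefore also reward a set of links for making edges of $T$ redundant. We show that the links of an optimal solution split into parts that together replace almost all of $U$ and make a constant fraction of the non-optimal tree edges redundant. Each part, together with $T$, has bounded carving width, so dynamic programming can search for such parts.

The main new step is a packing of redundancy certificates into disjoint blocks (Section 4). We then treat the blocks as hyperlinks in the sense of [RZZ] and bound the width of their unions (Section 5).

## 2. The decomposition theorem

Delete loops. Replace each vertex $v$ by a zero-cost cycle with $\deg(v)$ vertices, and attach one original edge to each of them. This gives an equivalent instance, so we assume that $G$ has maximum degree 3.

Fix a rooted spanning tree $T$. The other edges are *links*.

- A link $\ell$ *covers* the edges of the tree path $P(\ell)$ between its ends.
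- The *support* $\operatorname{supp}(K)$ of a link set $K$ is the union of these paths.
- $K$ is *$j$-thin* if every vertex lies on at most $j$ of these paths.
- $K$ *frees* $t\in T$ if every cut of $T\cup K$ containing $t$ has at least three edges. Equivalently, $T\cup K$ has three edge-disjoint paths between the ends of $t$.
- The *top* of a subtree is its vertex closest to the root. A path is *vertical* if its top is one of its ends.

We use two elementary facts.

**(A)** Every nonempty $S\subseteq T$ is the set of tree edges of exactly one cut. A link belongs to that cut if and only if it covers an odd number of edges of $S$.

**(B)** If a family of subtrees minimally covers some set of edges of a path $Q\subseteq T$, then every vertex of $T$ lies in at most two of the subtrees.

For (B), a subtree that contains $v$ and meets $Q$ contains the vertex of $Q$ nearest to $v$. Among three subpaths of $Q$ with a common vertex, one lies in the union of the other two.

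A *carving* of a graph is a tree of maximum degree 3 whose leaves are the vertices of the graph. Each edge of the carving displays a cut of the graph. The *width* (carving width) of the graph is the minimum, over all carvings, of the largest size of a displayed cut.

**Theorem 2.** *Let $L$ be a set of links covering $T$, where $T\cup L$ has maximum degree at most 3. Let $T^*\subseteq T$ be a set of edges freed by $L$, and let $(P_u)_{u\in U}$ be edge-disjoint vertical paths. Give these edges and paths nonnegative weights. For every integer $k\ge1$, there is a partition of $L$ such that:*

1. *$T\cup Z$ has width at most $62k+3$ for every part $Z$;*
2. *the paths $P_u$ that are covered by a single part carry at least a $1-1/k$ fraction of the path weight;*
3. *the edges of $T^*$ that are freed by a single part carry at least a $1/50000$ fraction of the weight of $T^*$.*

## 3. The algorithm

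This section derives Theorem 1 from Theorem 2.

**Lemma 3.** *In polynomial time, one can find a rooted spanning tree $T$, a link set $U$, and vertical paths $P_u\subseteq P(u)$, $u\in U$, that partition the edges of $T$, such that*
$$c(T)\le \mathrm{OPT},\qquad c(T)+c(U)\le2\,\mathrm{OPT}.$$

*Proof.* Following [KV], replace each edge by two opposite arcs of the same cost. Compute a cheapest pair $A_1,A_2$ of arc-disjoint spanning out-arborescences with a fixed root. This takes polynomial time. By Edmonds' branching theorem [E], the bidirected optimum contains such a pair, so $c(A_1)+c(A_2)\le2\,\mathrm{OPT}$. Assume $c(A_1)\le c(A_2)$, and let $T$ be the tree underlying $A_1$.

The vertex set below a tree edge $g$ is entered by some arc $(x,y)$ of $A_2$. This arc comes from a link, because the entering arc of $g$ belongs to $A_1$. Associate with this link the vertical path from $\operatorname{lca}(x,y)$ to $y$, which contains $g$.

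Process these paths by nondecreasing depth of their tops, and remove from each the edges of earlier paths. This removes an upper segment, so what remains is vertical. Discard links whose paths become empty. ∎

The next lemma is a weighted form of a result of DeVos, Johnson and Seymour [DJS]. We include a proof.

**Lemma 4.** *Let $H$ be 2-edge-connected, and let $F$ be a set of edges of $H$ lying in no 2-edge cut. In polynomial time, one can delete edges of total cost at least $c(F)/9$ while keeping $H$ 2-edge-connected.*

*Proof.* Let $S$ be a minimum spanning tree for the weights equal to $c$ on $F$ and $0$ elsewhere. Suppose that the edges of weight at most $\theta\ge0$ form $q\ge2$ components. Each component is left by at least three edges. Thus at least $3q/2$ edges have weight above $\theta$, and $S$ contains $q-1$ of them. Integrating over $\theta$ gives $c(F\setminus S)\ge c(F)/3$.

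Root $S$, and color the edges of $H\setminus S$ with three colors, by nondecreasing depth of the tops of their tree paths. Call an edge of $S$ *monochrome* if exactly one color currently covers it. When we color $e$, its path consists of at most two vertical halves. Along each half, the sets of previously colored covering edges are nested. Hence all monochrome edges of that half have the same color. Give $e$ a color different from these at most two colors.

In the end, every edge of $S$ that is covered at least twice sees two colors. Every edge of $S$ covered by an edge of $F\setminus S$ is covered at least twice. We may therefore delete the costliest color class of $F\setminus S$. ∎

Call the paths $P_u$ and the tree edges *items*. A link set *earns* a path by covering it, and earns a tree edge by freeing it.

**Lemma 5.** *Fix $w$. Given nonnegative item rewards and $\lambda\ge0$, one can find in polynomial time a link set $K$ maximizing its earned reward minus $\lambda c(K)$, subject to $T\cup K$ having width at most $w$.*

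*Proof.* A *labeling* chooses $K$ and gives every tree edge a "covered" bit and a "freed" bit. Consecutive edges of a path $P_u$ must have equal covered bits; this is a constraint at their common vertex. The *requirement* of a tree edge is 3 if its freed bit is set, otherwise 2 if its covered bit is set, and otherwise 0. Links have requirement 0.

A labeling is *valid* if every cut of $T\cup K$ has size at least the requirement of each of its edges. Assign the reward of $P_u$ to the covered bit of its first edge, and the reward of a tree edge to its freed bit. We must maximize an edge-additive objective over valid labelings. Split each edge's contribution equally between its ends.

A *partial solution* on $X\subseteq V$ labels the edges with an end in $X$. Its *state* records $X$, the labeled edges of $T\cup K$ leaving $X$, and a *profile*. The profile is the set of the following triples, over all $S\subseteq X$:

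- the set of edges leaving $X$ that have an end in $S$;
- the number of edges of $T\cup K$ between $S$ and $X\setminus S$, truncated at 3;
- the largest requirement among the latter edges, or 0 if there are none.

Allow only states with at most $w$ leaving edges. By (A), there are $O(|V|^w)$ possible sets $X$. There are polynomially many labeled boundaries, and constantly many profiles for each.

Enumerate the partial solutions on singletons. Then, by increasing $|X|$, combine pairs of states on disjoint sets that agree on the edges between them. The state of the union is determined by the two states, and the objective values add. Keep the best value for each state. At $X=V$, accept a state if each triple has second entry at least its third. Rooting a carving shows that this optimizes over exactly the valid labelings of width at most $w$. ∎

**Algorithm.** Set $\beta=2\cdot10^{-6}$, $k=8/\beta$, $w=62k+3$ and $\lambda=1+\beta/4$.

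1. Compute $T$, $U$ and the paths of Lemma 3. Give $P_u$ reward $c(u)$, and give $t\in T$ reward $c(t)/9$.
2. While Lemma 5 finds a set $K$ of positive value, buy $K$, *collect* the items it earns, and set their rewards to zero.
3. Let $H$ consist of $T$, all bought links, and all $u\in U$ whose paths were not collected. Apply Lemma 4 with $F$ the set of collected tree edges, and return the result.

*Proof of Theorem 1.* Every iteration collects a new item, so the algorithm runs in polynomial time. Every tree edge is covered in $H$, so $H$ is 2-edge-connected. No collected tree edge lies in a 2-edge cut of $H$, so Lemma 4 applies.

Let $\rho$ be the total collected reward. The bought links cost at most $\rho/\lambda$. Hence the output costs at most
$$c(T)+c(U)-(1-1/\lambda)\rho. \tag{1}$$
This is zero if $\mathrm{OPT}=0$, so scale to $\mathrm{OPT}=1$. We may assume $c(T)+c(U)\ge2-\beta/4$, since otherwise (1) already suffices.

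Let $O$ be an optimal solution. Put $L=O\setminus T$, $T^*=T\setminus O$ and $f=c(T\cap O)$. Every cut contains two edges of $O$. Thus $L$ covers $T$ and frees every edge of $T^*$.

Apply Theorem 2 with the initial rewards as weights. Since $\beta\le1/(9\cdot50000)$, the items earned by single parts have total initial reward at least
$$(1-1/k)\,c(U)+\beta\,(c(T)-f).$$
At termination, each part $Z$ earns uncollected reward at most $\lambda c(Z)$. As $c(L)=1-f$, we get
$$
\begin{aligned}
\rho&\ge(1-1/k)\,c(U)+\beta\,(c(T)-f)-\lambda(1-f)\\
&\ge c(T)+c(U)-(1-\beta)\,c(T)-2/k-\lambda\\
&\ge(2-\beta/4)-(1-\beta)-\beta/4-(1+\beta/4)=\beta/4.
\end{aligned}
$$
By (1), the output costs at most $2-(\beta/4)^2/(1+\beta/4)<2-10^{-13}$. ∎

It remains to prove Theorem 2. The constructions below are used only in the analysis.

## 4. Packing certificates into blocks

Call the edges of $T^*$ *targets*. First subdivide every link of $L$ once. Add one half to $T$ as a pendant edge, and let the other half play the role of the link. This does not affect covering or freeing of original edges, and it preserves the degree bound. It cannot decrease any width, since the new vertices can be deleted from a carving. So it suffices to treat the new instance, whose vertex set we again call $V$.

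Let $\Lambda(g)$ be the set of links of $L$ covering $g\in T$. Every link is now the only one covering its pendant edge. By (A), a set $K\subseteq L$ therefore frees a target $t$ if and only if
$$\Lambda(t)\cap K\ne\emptyset\quad\text{and}\quad \Lambda(t)\cap K\ne\Lambda(g)\cap K\ \text{ for all } g\in T\setminus\{t\}. \tag{2}$$

**Definition.** A *block* is a nonempty set $\Gamma\subseteq L$ with connected support, together with an ordered partition $(W_1,\dots,W_q)$ of $V$, such that:

- **(B1)** every link of $L$ has both ends in the same $W_i$;
- **(B2)** each $W_i$, and each $W_1\cup\dots\cup W_i$, is left by at most four tree edges, all of them in $\operatorname{supp}(\Gamma)$;
- **(B3)** the links of $\Gamma$ inside any one $W_i$ form a 23-thin set.

In particular, a nonempty 23-thin set with connected support is a block with $q=1$.

**Proposition 6.** *$L$ can be partitioned into blocks so that the targets freed by single blocks carry at least a $1/50000$ fraction of the target weight.*

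### 4.1 Removing few links affects few targets

Let $R\subseteq L$ be a set of *removed* links, and call the other links *available*. Define
$$\Lambda_R(g)=\Lambda(g)\setminus R,\qquad [t]=\{g\in T:\Lambda_R(g)=\Lambda_R(t)\}.$$
We call $[t]$ the *class* of $t$.

A target $t$ is *regular* if $\Lambda_R(t)\ne\emptyset$ and all $g\in[t]\setminus\{t\}$ have the same set $\Lambda(g)$. By (2) with $K=L$, a class contains at most two regular targets.

If $t$ is regular and $[t]\ne\{t\}$, choose $\bar t\in[t]\setminus\{t\}$. The *signature* of $t$ is the symmetric difference
$$\Delta(t)=\Lambda(t)\oplus\Lambda(\bar t).$$
It is a nonempty subset of $R$ and does not depend on the choice of $\bar t$.

**Lemma 7.** *At most $10|R|$ targets are irregular. The regular targets have at most $4|R|$ distinct signatures.*

*Proof.* Mark the at most $2|R|$ ends of removed links. We use the fact that the edges of a tree with $p$ marked nodes split the marks in at most $2p$ nontrivial ways.

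If $\Lambda_R(t)=\emptyset$, then $\Lambda(t)$ is determined by how $t$ splits the marks in $T$. Distinct targets have distinct nonempty sets $\Lambda(t)$. So there are at most $4|R|$ such targets.

The other targets are not bridges of $M=T\cup(L\setminus R)$. Contract the bridges of $M$, identify each 3-edge-connected class of vertices, and delete loops. The result is a cactus, and the 2-edge cuts of $M$ containing no bridge are exactly the pairs of edges on a common cycle of it [DKL]. If a non-bridge target $t$ lies on no cycle of the cactus, then $[t]=\{t\}$. Otherwise, $[t]$ consists of the tree edges on its cycle.

Consider the incidence tree of the nodes and cycles of the cactus. Call a node $y$ of a cycle $C$ *active* if, after deleting $C$ from the incidence tree, the component of $y$ contains a mark. Both ends of a target on $C$ are active. Otherwise the two edges of $C$ at an inactive end would form a 2-edge cut of $T\cup L$.

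Thus a cycle with $d$ active nodes contains at most $d$ targets. If $d\ge3$, the cycle has degree $d$ in the subtree of the incidence tree spanned by the marks. This subtree has at most $2|R|$ leaves, so its degrees that are at least 3 sum to at most $6|R|$.

If $d=2$, a target $t$ on the cycle joins the two active nodes. All cuts $\{t,g\}$ with $g\ne t$ on the cycle then split the marks in the same way, so the same links cross them. Hence $t$ is regular. Its signature, if any, is determined by this split, which is induced by an edge of the incidence tree. There are at most $4|R|$ such splits. ∎

### 4.2 Certificates

Fix $R$ and a regular target $t$. Let
$$Q_t=\bigcap_{\ell\in\Lambda_R(t)}P(\ell).$$
This is a path containing $[t]$. It consists of at most two vertical *legs* descending from its top $x$.

**Anchors.** There are at most two links in $\Lambda_R(t)$ whose paths intersect exactly in $Q_t$. To see this, assume $|\Lambda_R(t)|\ge2$. At each end of $Q_t$, partition $\Lambda_R(t)$ according to the next edge of the link's path, putting each link that ends there in its own part. Both partitions have at least two parts. So some two links are separated by both partitions. Fix such links and call them the *anchors* of $t$.

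**Cover links.** The *trace* of an available link $\ell\notin\Lambda_R(t)$ is $P(\ell)\cap Q_t$, provided this contains an edge. Every edge of $Q_t\setminus[t]$ lies in a trace. Among the inclusion-maximal traces, choose a minimal family covering $Q_t\setminus[t]$. Choose one link for each trace in the family, and call these the *cover links*.

The *certificate* $C_t$ consists of the anchors and the cover links. Its support is connected, and it is 4-thin by (B). For every $g\notin[t]$, some link of $C_t$ covers exactly one of $t$ and $g$. By (2):

**(C)** If $[t]=\{t\}$, then $C_t$ frees $t$. Otherwise, $C_t\cup\{e\}$ frees $t$ for every $e\in\Delta(t)$.

**Inner links.** Let $Q_t^\circ$ be the union of $x$ and all traces containing $x$. A cover link is *inner* if its trace contains no end of $Q_t$ and no vertex of $Q_t^\circ$. A maximal trace that meets $Q_t^\circ$ contains $x$ or an end of $Q_t^\circ$. So the trace of every non-inner cover link contains one of five fixed vertices. By (B), at most 10 cover links are not inner.

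Let $\ell$ be inner. Its trace $\sigma$ is vertical; let $a$ be its top. The parent edge of $a$ lies in $Q_t$ but not in $P(\ell)$, so $a$ is also the top of $P(\ell)$. We call $a$ the *apex* of $\ell$. The edge of $Q_t$ immediately below $\sigma$ is the *foot* of $\ell$; it is not covered by $\ell$.

Let $\sigma^+$ be $\sigma$ together with the parent edge of $a$. For every available link $\ell'$,
$$P(\ell')\supseteq\sigma^+\iff\ell'\in\Lambda_R(t), \tag{3}$$
$$P(\ell')\text{ contains the }a\text{–}x\text{ path}\iff\ell'\in\Lambda_R(t). \tag{4}$$
Here (3) holds because $\sigma$ is a maximal trace, and (4) holds because $a\notin Q_t^\circ$.

**Lemma 8.** *For a fixed $R$, let $\ell_1,\ell_2$ be inner links of regular targets $t_1,t_2$, respectively. If they have the same foot or the same apex, then $[t_1]=[t_2]$.*

*Proof.* Write $\sigma_i$ for the traces and $Q_i$ for $Q_{t_i}$.

Suppose the feet agree. Then the traces have the same bottom vertex, so they are nested. If $\sigma_1\subsetneq\sigma_2$, then $P(\ell_2)\supseteq\sigma_1^+$. By (3), $\ell_2$ covers all of $Q_1$, including the common foot, which is impossible. By symmetry $\sigma_1=\sigma_2$, and (3) gives the claim.

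Suppose both apices equal $a$. The paths from $a$ to the tops of $Q_1$ and $Q_2$ are nested. By (4), we may assume $\Lambda_R(t_1)\subseteq\Lambda_R(t_2)$, and hence $Q_2\subseteq Q_1$.

Suppose some link lies in $\Lambda_R(t_2)\setminus\Lambda_R(t_1)$. Its trace on $Q_1$ contains $Q_2$, including the parent edge of $a$. Since $\sigma_1$ is maximal, $\sigma_1\not\subseteq Q_2$. Thus $\sigma_1$ contains the whole portion of $Q_2$ below $a$.

The link $\ell_1$ misses the parent edge of $a$, so $\ell_1\notin\Lambda_R(t_2)$. Its trace on $Q_2$ strictly contains $\sigma_2$, because $\sigma_2$ does not reach an end of $Q_2$. This contradicts the maximality of $\sigma_2$. ∎

### 4.3 Choosing almost disjoint certificates

We pick targets one at a time, starting with $R=\emptyset$. When a target is picked, its path, certificate and inner links are frozen, as are $\bar t$ and the signature if they exist.

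Suppose $m$ targets have been picked. Let $B$ be the smallest subtree containing the root and their paths $Q_s$. A *branch vertex* is a vertex with at least two children in $B$. The edges of $B$ from it to these children are *branch edges*. There are at most $2m$ branch vertices and at most $4m$ branch edges.

Construct a certificate for each regular target with respect to the current $R$. Call a regular target $t$ *eligible* if:

- $[t]$ contains no previously picked target; and
- no inner link of $C_t$ has a branch vertex as its apex or a branch edge as its foot.

Pick a heaviest eligible target $t$. Add to $R$ its anchors, its non-inner cover links, and those of its inner links that belong to the certificate of an earlier pick. Stop when no target is eligible.

By this rule, every link belongs to at most two picked certificates. An available link belongs to at most one, and only as an inner link.

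**Lemma 9.** *Each step removes at most 16 links. Each picked certificate shares links with at most 16 earlier ones. The picked targets carry at least a $1/174$ fraction of the target weight.*

*Proof.* We first show that at most four inner links of the new certificate $C_t$ were used before. Let $\ell$ be such a link. It was inner for an earlier pick $s$. Let $\sigma_s,\sigma_t$ be its traces on $Q_s,Q_t$. Both descend from the apex $a$ of $\ell$.

*We cannot have $\sigma_s\subseteq\sigma_t$.* If we did, every link of $\Lambda_R(t)$ would cover $\sigma_s^+$. These links were available when $s$ was picked, so by (3) they cover $Q_s$. Hence $Q_s\subseteq Q_t$. The foot of $\ell$ for $s$ then lies in $Q_t\setminus P(\ell)$, which forces $\sigma_s=\sigma_t$. Applying (3) to both targets gives $\Lambda_R(s)=\Lambda_R(t)$, contrary to eligibility.

Two cases remain.

- *The traces leave $a$ by different child edges.* Since $a$ is not a branch vertex, the first edge of $\sigma_t$ is not in $B$, although $a\in B$.
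- *$\sigma_t\subsetneq\sigma_s$.* The bottom vertex of $\sigma_t$ has a child edge in $\sigma_s\subseteq B$, and the foot of $\ell$ for $t$ is another child edge. Since this foot is not a branch edge, it is not in $B$.

In either case, $\sigma_t$ contains the lowest vertex of $B$ on its leg of $Q_t$. There are at most two legs, so (B) gives at most four such links.

Thus a step removes at most $2+10+4=16$ links. These include all previously used links of $C_t$, and each was in at most one earlier certificate. This proves the first two claims.

After $m$ picks, Lemma 7 gives at most $160m$ irregular targets. By Lemma 8, the ineligible regular targets lie in at most $m+2m+4m$ classes, so there are at most $14m$ of them. Hence, if there are more than $174m$ targets, one of the $174m+1$ heaviest is eligible. Summing over $m$ proves the last claim. ∎

Next we supply the extra link required by (C). Consider any family $\mathcal D$ of distinct signatures of picked targets, and let $R'=\bigcup\mathcal D$. For each $\Delta\in\mathcal D$, take a picked target $t$ with signature $\Delta$. With respect to $R'$, we have $\bar t\in[t]$. So, with respect to $R'$, the target $t$ is either irregular or regular with signature $\Delta$. Lemma 7 gives
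$$|\mathcal D|\le14\,|R'|.$$
By Hall's theorem, we can assign to each signature $\Delta$ a *spine* $e(\Delta)\in\Delta$ so that every link is the spine of at most 14 signatures.

Say that a picked target $t$ *conflicts* with an earlier pick $s$ if $C_s$ meets $C_t$ or contains the spine of $\Delta(t)$. Each target conflicts with at most $16+2$ earlier ones, so the conflict graph is 19-colorable. Keep only a heaviest color class. Then, for each spine, keep only the targets of its heaviest remaining signature. Targets of the color class without a signature are all kept.

The kept targets carry at least a fraction
$$\frac1{174\cdot19\cdot14}>\frac1{50000} \tag{5}$$
of the target weight. Their certificates are pairwise disjoint, and their distinct signatures have distinct spines. No such spine lies in a kept certificate. Indeed, the spine of $\Delta(t)$ was removed before $t$ was picked, and earlier certificates containing it conflict with $t$.

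### 4.4 Targets with a common signature

**Lemma 10.** *Let $S\ne\emptyset$ be the set of kept targets with signature $\Delta$. Put $e=e(\Delta)$ and $K=\bigcup_{t\in S}C_t$. Some block $\Gamma\subseteq K\cup\{e\}$ frees every target in $S$.*

*Proof.* For $t\in S$, consider the cut whose tree edges are $t$ and $\bar t$. The links crossing it are exactly those of $\Delta$. Let $X_t$ be its side containing a fixed end of $e$.

The forest $T\setminus\{t,\bar t\}$ has three components. The middle one is one side of the cut, and the other two are joined by an anchor of $t$. Since $K\cap\Delta=\emptyset$, both sides are connected in $T\cup K$ and in $M=T\cup(L\setminus\Delta)$.

*The sets $X_t$ form a chain.* Let $s,t\in S$, with $s$ picked first. Eligibility of $t$ gives
$$\Lambda(s)\setminus\Delta\ne\Lambda(t)\setminus\Delta. \tag{6}$$
In particular, $s,\bar s,t,\bar t$ are distinct. Suppose $X_s$ and $X_t$ are not nested. Both separate the ends of $e$ in the same way, so all four corners of the two cuts are nonempty. Connectivity of the four sides gives an edge of $M$ between each of the four adjacent pairs of corners. These edges must be $s,\bar s,t,\bar t$. Some corner then has boundary $\{s,t\}$ in $M$, contradicting (6) and (A).

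Write the chain as $X_1\subset\dots\subset X_q$, with targets $t_1,\dots,t_q$. Define *layers*
$$V_0=X_1,\qquad V_i=X_{i+1}\setminus X_i\quad(0<i<q),\qquad V_q=V\setminus X_q.$$
The edges $t_i$ and $\bar t_i$ join $V_{i-1}$ to $V_i$. The links of $\Delta$ join $V_0$ to $V_q$. All other edges of $T\cup L$ lie inside layers.

*Thinning the layers.* Define $K'\subseteq K$ as follows. From each $C_{t_i}$, take the links inside $V_{i-1}$ or $V_i$. Each forest $T[V_i]$ has at most four components. So we can add at most three links of $K$ per layer to ensure that each layer has the same components in $T\cup K'$ as in $T\cup K$. The same then holds for every union of layers. Within one layer, $K'$ is $(4+4+3)$-thin.

*The set $K'\cup\{e\}$ frees each $t_i$.* By (C), the graph $T\cup C_{t_i}\cup\{e\}$ has three edge-disjoint paths between the ends of $t_i$. Consider the sets $X_{i-1}$ and $V\setminus X_{i+1}$, when they exist. Each avoids the ends of $t_i$ and has only three boundary edges in this graph. So the three paths together visit each set at most once. Reroute each visit inside the same set using $T\cup K'$. All other links on the paths already lie in $K'\cup\{e\}$.

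*Forming the block.* Both sides of $X_i$ remain connected in $T\cup K'$. Hence some link of $K'$ covers both $t_i$ and $\bar t_i$. The spine covers one of them. So the component of $\operatorname{supp}(K'\cup\{e\})$ containing $P(e)$ contains all the edges $t_i,\bar t_i$.

Let $\Gamma$ consist of the links of $K'\cup\{e\}$ in this component. Only bridges of $T\cup K'\cup\{e\}$ leave the component, so $\Gamma$ still frees every $t_i$. Take $W_i=V_i$ for $1\le i<q$, and $W_q=V_0\cup V_q$. Properties (B1) and (B2) follow from the description of the layers. Property (B3) holds because $11+11+1=23$. ∎

*Proof of Proposition 6.* Take the blocks of Lemma 10, and the certificates of the kept targets that have no signature. These are pairwise disjoint blocks, and each kept target is freed by one of them. Make every remaining link a singleton block, and use (5). ∎

## 5. Merging blocks

### 5.1 Covering the vertical paths

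The following is a version of the hyperlink decomposition theorem of Ravi, Zhang and Zlatin [RZZ], which extends that of Traub and Zenklusen [TZ]. We include a proof, using their choice of covers.

**Lemma 11.** *Suppose a family of subtrees of $T$ covers the weighted, edge-disjoint vertical paths $P_u$. The family can be partitioned so that every vertex lies in at most $2k$ subtrees of each part, and the paths covered by single parts carry at least a $1-1/k$ fraction of the weight.*

*Proof.* A minimal cover of $P_u$ has exactly one member $A_u$ containing the top edge of $P_u$. Choose a minimal cover for which the top of $A_u$ is deepest. Let $N_u$ be the set of its other members.

For each member of $N_u$, the parent edge of its top lies in $P_u$. Hence the sets $N_u$ are pairwise disjoint. Make $A_u$ the parent of every member of $N_u$. Tops strictly descend from parent to child, so this defines a forest on the subtrees.

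Let $D_u$ be the vertex set below the top edge of $P_u$. Let $S_u$ be the union of the members of $N_u$ and all their descendants in the forest. If $S_u$ is nonempty, then it is connected, lies in $D_u$, and contains the bottom vertex of $P_u$.

*Claim. Let $u\ne v$. If $A_u=A_v$, or if $A_u,A_v\in N_x$ for some $x$, then $S_u$ and $S_v$ are vertex-disjoint.*

Suppose they meet. Then $D_u$ and $D_v$ are nested, say $D_v\subsetneq D_u$. Since the paths are edge-disjoint, the bottom vertex of $P_u$ is outside $D_v$. So the connected graph $S_u\cup S_v$ contains all of $P_v$. Thus $P_v$ has a cover by subtrees inside $D_u$, and by our choice the top of $A_v$ lies in $D_u$.

But the top of $A_u$ lies outside $D_u$, which rules out $A_u=A_v$. If $A_u,A_v\in N_x$, then both tops lie on $P_x$, so $P_x$ contains the top edge of $P_u$. This is impossible because $x\ne u$. The claim follows.

Define the *level* of $u$ as the depth of $A_u$ in the forest. Choose a residue class of levels modulo $k$ of least weight. For each $u$ in this class, delete the forest edges from $A_u$ to $N_u$. The remaining trees are our parts. Every other path $P_u$ is covered by a single part.

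Each part has height at most $k-1$. Consider distinct $u,v$ of the same level whose forest edges remain in one part. Tracing upward reaches a pair as in the claim, so $S_u$ and $S_v$ are disjoint. By (B), a vertex therefore lies in at most two subtrees at each depth of the part. ∎

### 5.2 Bounding the width

Write $d(X)$ for the number of edges leaving $X$ in the graph under consideration. We use the duality theorem of Robertson and Seymour [RS, Section 3] (see also [GGRW]), applied to the cut function.

**Tangle duality.** *Suppose a graph of maximum degree at most $w$ has width greater than $w$. Then one can declare exactly one of $X$ and $V\setminus X$ to be* small*, for every $X\subseteq V$ with $d(X)\le w$, so that all singletons are small and no three small sets cover $V$.*

The three sets need not be distinct. It follows that a subset of a small set, or a union of two small sets, is small whenever its cut has size at most $w$.

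**Lemma 12.** *Let $Z$ be a union of blocks such that every vertex lies in at most $h$ of their supports. Then $T\cup Z$ has width at most $31h+3$.*

*Proof.* Suppose not, and apply tangle duality to $T\cup Z$ with $w=31h+3$.

*Step 1: one small set per block.* Consider a block $\Gamma$. By (B1) and (B2), its sets $W_i$ and their prefix unions have cuts of size at most 4. If all $W_i$ were small, then all prefix unions would be small, including $V$. So some $W_i$ is not small. Put $Y_\Gamma=V\setminus W_i$. Then:

- $Y_\Gamma$ is small;
- no link leaves $Y_\Gamma$;
- at most four tree edges leave $Y_\Gamma$, all in $\operatorname{supp}(\Gamma)$;
- the links of $\Gamma$ outside $Y_\Gamma$ form a 23-thin set.

Let $\mathcal Y$ be the family of distinct inclusion-maximal sets $Y_\Gamma$, each associated with one block that defines it. The links of $Z$ outside $\bigcup\mathcal Y$ form a $23h$-thin set.

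*Step 2: few sets are near any vertex.* Call $Y_\Gamma\in\mathcal Y$ *near* $v$ if $v\in Y_\Gamma$ or $v\in\operatorname{supp}(\Gamma)$. We show that at most $2h$ sets are near $v$. At most $h$ have $v$ in the support. Consider the others, and root $T$ at $v$ for this step.

Let $a_\Gamma$ be the top of $\operatorname{supp}(\Gamma)$, and let $D_\Gamma$ be its set of descendants, including itself. The set $V\setminus D_\Gamma$ is connected, contains $v$, and contains no boundary edge of $Y_\Gamma$. Hence
$$V\setminus D_\Gamma\subseteq Y_\Gamma.$$
Two small sets cannot cover $V$. So the sets $D_\Gamma$ pairwise intersect, and are therefore nested. Let $D_{\Gamma_0}$ be the smallest.

Suppose $a_{\Gamma_0}\notin\operatorname{supp}(\Gamma)$ for one of these blocks. Then $\operatorname{supp}(\Gamma)$ avoids $D_{\Gamma_0}$, so $D_{\Gamma_0}$ lies entirely inside or entirely outside $Y_\Gamma$. In the first case, $Y_\Gamma\cup Y_{\Gamma_0}=V$. In the second, $Y_\Gamma\subseteq Y_{\Gamma_0}$, contrary to maximality. Thus all these supports contain $a_{\Gamma_0}$, and there are at most $h$ of them.

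Also, a set $Y_\Gamma$ that is not near $v$ lies within one component of $T-v$. Otherwise it would have boundary edges in two different directions from $v$, and the connected support of $\Gamma$ would contain $v$.

*Step 3: making the sets disjoint.* Cut functions satisfy
$$d(Y\setminus Y')+d(Y'\setminus Y)\le d(Y)+d(Y').$$
So whenever two of our sets overlap, we can subtract one from the other while keeping all cut sizes at most 4. Repeating this gives pairwise disjoint sets $\widehat Y\subseteq Y$, for $Y\in\mathcal Y$, with the same union as $\mathcal Y$. Each $\widehat Y$ is small, has $d(\widehat Y)\le4$, and is left by no link.

*Step 4: the contradiction.* Form a carving from $T$ by attaching a leaf for each vertex and splitting each node of degree 4 into two nodes of degree 3. For every cut it displays, there is a vertex $v$ such that no component of $T-v$ is split by the cut. Now move all vertices of each nonempty $\widehat Y$ to the leaf of one of them.

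Consider a displayed cut and its vertex $v$. By Step 2, the cut split at most $2h$ sets $\widehat Y$ before the move. After the move, every edge in the cut is one of the following:

- one of at most $8h$ boundary edges of those sets;
- one of at most three tree edges at $v$;
- one of at most $23h$ links outside $\bigcup\mathcal Y$ whose paths contain $v$.

So every displayed cut has size at most $w$. Orient each edge of the carving away from its small side. Each leaf holds a set $\widehat Y$, a singleton, or the empty set, so no leaf is a sink. Some internal node is therefore a sink. Its at most three branches are small and cover $V$, a contradiction. ∎

*Proof of Theorem 2.* Partition $L$ into blocks by Proposition 6. Their supports are subtrees covering $T$. Apply Lemma 11 to these supports, and unite the blocks within each part. Statement 2 follows from Lemma 11. Statement 3 follows from Proposition 6, since adding links preserves freeing. Statement 1 follows from Lemma 12 with $h=2k$. ∎

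This completes the proof of Theorem 1.

## References

- **[B+]** M. Bosch-Calvo, M. Garg, F. Grandoni, F. Hommelsheim, A. Jabal Ameli, A. Lindermayr. A 5/4-approximation for two-edge connectivity. STOC 2025.
- **[CDKS]** V. Cohen-Addad, M. Drygala, N. Klein, O. Svensson. A strong linear programming relaxation for weighted tree augmentation. arXiv:2603.29582, 2026.
- **[CN]** N. Cohen, Z. Nutov. A (1+ln 2)-approximation algorithm for minimum-cost 2-edge-connectivity augmentation of trees with constant radius. *Theoret. Comput. Sci.*, 2013.
- **[DJS]** M. DeVos, T. Johnson, P. Seymour. Cut coloring and circuit covering. Manuscript.
- **[DKL]** E. Dinitz, A. Karzanov, M. Lomonosov. On the structure of the system of minimum edge cuts in a graph. *Studies in Discrete Optimization*, 1976.
- **[E]** J. Edmonds. Edge-disjoint branchings. *Combinatorial Algorithms*, 1973.
- **[FJ]** G. Frederickson, J. JáJá. Approximation algorithms for several graph augmentation problems. *SIAM J. Comput.*, 1981.
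- **[GGRW]** J. Geelen, B. Gerards, N. Robertson, G. Whittle. Obstructions to branch-decomposition of matroids. *J. Combin. Theory Ser. B*, 2006.
- **[GJT]** F. Grandoni, A. Jabal Ameli, V. Traub. Breaching the 2-approximation barrier for the forest augmentation problem. STOC 2022.
- **[HK]** F. Hommelsheim, J. Kollenberg. Breaking the factor-two barrier for bounded-cost weighted two-edge-connected spanning subgraph. arXiv:2612.07810, 2026.
- **[HLL]** F. Hommelsheim, A. Lindermayr, Z. Liu. A better-than-5/4-approximation for two-edge connectivity. Preprint, 2025.
- **[J]** K. Jain. A factor 2 approximation algorithm for the generalized Steiner network problem. *Combinatorica*, 2001.
- **[KV]** S. Khuller, U. Vishkin. Biconnectivity approximations and graph carvings. *J. ACM*, 1994.
- **[RS]** N. Robertson, P. Seymour. Graph minors X. Obstructions to tree-decomposition. *J. Combin. Theory Ser. B*, 1991.
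- **[RZZ]** R. Ravi, W. Zhang, M. Zlatin. Approximation algorithms for Steiner tree augmentation problems. SODA 2023; arXiv:2207.07983.
- **[TZ]** V. Traub, R. Zenklusen. Better-than-2 approximations for weighted tree augmentation and applications to Steiner tree. *J. ACM* 72(2), 2025.
- **[Z]** A. Zelikovsky. Better approximation bounds for the network and Euclidean Steiner tree problems. Technical report, University of Virginia, 1996.
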